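\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bG}{\mathbb G}
\newcommand{\bE}{\mathbb E}
\newcommand{\gog}{\mathfrak g}
\newcommand{\goh}{\mathfrak h}
\newcommand{\gom}{\mathfrak m}
\newcommand{\gon}{\mathfrak n}
\newcommand{\gov}{\mathfrak v}
\newcommand{\gow}{\mathfrak w}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sh}{\mathsf h}
\newcommand{\sI}{\mathsf I}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
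\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On Discrete Groups Containing a Lattice of a Large Subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple Lie group of higher rank, and let $H$ be a subgroup that meets every maximal unipotent subgroup of $G$ in positive dimension. We prove that a Zariski dense discrete subgroup of $G$ containing a lattice of $H$ is a lattice, and we give a polynomially effective form of this statement. This answers a question of Nori for all such pairs, including the case of cocompact lattices of $H$.
\end{abstract}

\maketitle

\section{Introduction}

A Zariski dense discrete subgroup of a simple Lie group $G$ of higher rank is often forced to be a lattice once it contains a big enough arithmetic piece. The classical results of this kind concern unipotent pieces. Tits \cite{Ti} and Venkataramana \cite{Ve} showed that suitable unipotent subgroups generate subgroups of finite index in non-uniform arithmetic groups. Work of Oh \cite{Oh1}, completed by Benoist and Miquel \cite{BM}, shows that a Zariski dense discrete subgroup meeting a nontrivial horospherical subgroup in a lattice is a lattice of $G$. In 1983 Nori asked for conditions on a subgroup $H\subset G$ under which every Zariski dense discrete subgroup $\Gamma$ that meets $H$ in a lattice, in particular in a cocompact one, is a lattice of $G$; see \cite{CV}.

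The closest earlier work is that of Chatterji and Venkataramana \cite{CV}. They prove superrigidity of $\Gamma$ when $H$ has higher rank and acts on the Furstenberg boundary of $G$ with sufficiently big isotropy groups. This places $\Gamma$ inside an arithmetic lattice. They obtain finite index in a number of cases where $\Gamma\cap H$ is not cocompact, for instance when it contains $\SL_3(\bZ)$, by using its unipotent elements. Some condition on the pair is necessary: Danciger, Gu\'eritaud and Kassel \cite{DGK} constructed Zariski dense discrete subgroups of $\SL_n(\bR)$ of infinite covolume that contain a lattice of a simple subgroup of higher rank. As far as we know, no general criterion was available for cocompact $\Gamma\cap H$. We give one, and it needs no assumption on the rank of $H$.

Let $\bG$ be a connected almost $\bR$-simple algebraic group of real rank at least two, and put $G=\bG(\bR)^\circ$. Let $P$ be a minimal parabolic subgroup with unipotent radical $N$. We call a closed connected subgroup $H\subset G$ \emph{large} if
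\begin{equation}\label{eq:large}
\Ad(g)\goh\cap\gon\neq\{0\}\qquad\text{for every }g\in G,
\end{equation}
where $\goh$ and $\gon$ are the Lie algebras of $H$ and $N$.

\begin{thm}\label{thm:main}
Let $H\subset G$ be large, and let $\Gamma\subset G$ be a Zariski dense discrete subgroup such that $\Gamma\cap H$ is a lattice in $H$. Then $\Gamma$ is a lattice in $G$.

Moreover, there are $\gamma_1,\dots,\gamma_d\in\Gamma$, with $d\le\dim N$, such that every subgroup $\Delta$ of finite index in $\Gamma\cap H$ satisfies
\[
\bigl[\Gamma:\langle\gamma_1\Delta\gamma_1^{-1},\dots,\gamma_d\Delta\gamma_d^{-1}\rangle\bigr]\ll[\Gamma\cap H:\Delta]^{\kappa_1}.
\]
Here $\kappa_1$ depends only on $G$, and the implicit constant depends only on $G$, $H$ and $\Gamma$.
\end{thm}

By Margulis' arithmeticity theorem \cite{Ma}, $\Gamma$ is then arithmetic. The second statement is an analogue of Tits' theorem that also applies to cocompact lattices. We check in \S\ref{sec:large} that the following subgroups, among others, are large:
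\begin{gather*}
\SL_k(\bR)\subset\SL_n(\bR)\ \ (2k\ge n+2),\qquad \Sp_{2n}(\bR)\subset\SL_{2n}(\bR),\\
\SO(p,q-1)\subset\SO(p,q)\ \ (p,q\ge2,\ p+q\ge5),\qquad \SU(p,q-1)\subset\SU(p,q)\ \ (p,q\geq2).
\end{gather*}
Here and below orthogonal groups stand for their identity components.

\begin{cor}\label{cor:max}
Let $H$ be a large noncompact simple subgroup whose Lie algebra is a maximal proper subalgebra of $\operatorname{Lie}(G)$. Let $\Delta$ be a lattice in $H$. A discrete subgroup of $G$ containing $\Delta$ either contains it with finite index or is an arithmetic lattice in $G$. The second case can occur only if $\Delta$ is arithmetic.
\end{cor}

For example, a non-arithmetic lattice of $\SO(n,1)$, $n\ge3$, has finite index in every discrete subgroup of $\SO(n,2)$ that contains it.

In outline the proof resembles the work of Aka, Einsiedler, Li and Mohammadi \cite{AELM} on effective equidistribution of closed orbits, which builds on \cite{EMV}. They follow unipotent trajectories on a closed orbit in order to gain almost invariance in new directions. It is enough for them to reach a horospherical subgroup, because decay of matrix coefficients on the ambient space then finishes the argument. We work in a quotient that is not yet known to have finite volume, and we reach a normal subgroup $W$ of the horospherical group $N$.

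There are two main differences. First, the pigeonhole principle is not available in infinite volume. We get new directions from the closed orbits of several conjugates of $H$ through one point. By \eqref{eq:large}, each of these orbits contains a line of $N$ through the point. Second, we do not prove almost invariance of a measure. We show that a typical $W$-orbit returns to a fixed compact set on a proportion at least $R^{-\varepsilon}$ of the ball of radius $R$, up to a constant factor. An entropy estimate takes the place of the effective ergodic theorem, so the closed orbits need no spectral gap. The uniform spectral gap given by property (T) then bounds the volume of the quotient.

Several other ingredients have well known models. Freezing the directions of the lines and then inducting on scales is how the multilinear Kakeya inequality is proved in \cite{BCT,Gu}. Summing entropy over scales is in the spirit of \cite{HS}. The last step is a form of the growth gap for subgroups of infinite covolume due to Leuzinger \cite{Le} and Quint \cite{Qu}.

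We do not classify all pairs for which Nori's question has a positive answer. The method gives nothing for subgroups that are not large, such as $\SO(2,1)\subset\SL_3(\bR)$. For the subgroups $\SO(k,1)\subset\SO(p,q)$ with $p>q\ge 2$ our condition is exactly the right one; see Remark~\ref{rem:sharp}.

\section{Notation and Preliminaries}

\subsection{Constants and their dependency}
The exponents $\kappa_1,\kappa_2,\dots$ are positive and depend only on $G$. The constants $c_1,c_2,\dots$ and those implicit in $\ll$ and $O(\cdot)$ may depend on $G$, $H$, $\Gamma$ and on the choices made in Lemmas~\ref{lem:span} and~\ref{lem:chow}. They never depend on $\Delta$. They do not depend on the parameters $k,l,R,\varepsilon$ introduced later unless a subscript says so.

\subsection{Setup}
We fix a Euclidean norm $\|\cdot\|$ on $\gog=\operatorname{Lie}(G)$, a maximal compact subgroup $K\subset G$, and a Haar measure $m$ on $G$. The measure induced on the quotient of $G$ by a discrete subgroup is also denoted by $m$. It is not normalized and may be infinite.

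\subsection{Spectral input}
Since $G$ is simple of higher rank, its matrix coefficients decay uniformly; see \cite{Co} and \cite[Thm.~1.1--1.2]{Oh2}. That is, there is $\kappa_2$ such that
\[
|\langle\pi(g)f,f\rangle|\ll\|\Ad(g)\|^{-\kappa_2}\|f\|^2
\]
for every unitary representation $\pi$ of $G$ without nonzero invariant vectors, every $K$-fixed vector $f$, and every $g\in G$.

Let $\Lambda\subset G$ be discrete, put $X=G/\Lambda$, and let $\Omega\subset X$ be $K$-invariant and of finite measure. Separating the projection of $1_\Omega$ to the constants in $L^2(X)$ gives
\begin{equation}\label{eq:decay}
m(\Omega\cap g^{-1}\Omega)\ll\frac{m(\Omega)^2}{m(X)}+\|\Ad(g)\|^{-\kappa_2}m(\Omega).
\end{equation}
The first term is zero if $m(X)=\infty$. The implicit constant does not depend on $\Lambda$.

\subsection{Entropy}
We write $\sH$ for Shannon entropy, $\sh$ for differential entropy with respect to Lebesgue measure, and $\sI$ for mutual information. Besides the chain rule for $\sH$, we use the following facts and their conditional versions; see \cite{CT}.
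\begin{enumerate}
\item[(E-1)] For $\psi\geq0$ we have $\sh(x)+\bE\log\psi(x)\le\log\int\psi$. In particular, if $x$ takes values in a set of measure $v$, then $\sh(x)\le\log v$. Equality holds for the uniform distribution.
\item[(E-2)] We have $\sI(x;y)=\sh(x)-\sh(x\mid y)$. This quantity is symmetric, and it does not increase when $y$ is replaced by a function of $y$.
\end{enumerate}

\begin{lem}\label{lem:poly}
Let $\Phi:\bR^d\to\bR^d$ be a polynomial map of degree at most $\sigma$ whose Jacobian determinant $J$ is not identically zero. If $s$ is a random point of $[-1,1]^d$ with bounded density, then
\[
\sh(\Phi(s))\ge(1+2d\sigma)\,\sh(s)-O_\Phi(1).
\]
\end{lem}

\begin{proof}
Let $p$ and $q$ be the densities of $s$ and $\Phi(s)$. By B\'ezout's theorem, a fiber of $\Phi$ has at most $\sigma^d$ points at which $J\neq0$. Given $\Phi(s)$, the point $s$ has conditional probability $p(s)/\bigl(|J(s)|\,q(\Phi(s))\bigr)$. Therefore
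\[
\sh(s)+\bE\log|J(s)|-\sh(\Phi(s))=\sH(s\mid\Phi(s))\le d\log\sigma.
\]
The degree of $J$ is at most $d\sigma$. By the Remez inequality \cite{BG}, the subset of $[-1,1]^d$ where $|J|\le t$ has measure $\ll_\Phi t^{1/(d\sigma)}$. Hence $\psi=|J|^{-1/(2d\sigma)}$ is integrable on the cube. Now (E-1) gives $\bE\log|J(s)|\ge2d\sigma\,\sh(s)-O_\Phi(1)$, and the lemma follows.
\end{proof}

\section{Structure of large subgroups}\label{sec:large}

We begin with examples. Note that a closed connected subgroup containing a large subgroup is large.

\begin{prop}\label{prop:examples}
The subgroup $H\subset G$ is large in each of the following cases.
\begin{enumerate}
\item $\SL_k\subset\SL_n$ over $\bR$ or $\bC$, embedded as a block, with $2k\ge n+2$. In particular, $\SL_k\times\SL_l\subset\SL_{k+l}$ is large if $k\ge l+2$.
\item $\Sp_{2n}\subset\SL_{2n}$ over $\bR$ or $\bC$.
\item $\Sp_{2k}\subset\Sp_{2n}$ over $\bR$ or $\bC$, with $2k>n$.
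\item $G$ is $\SO(p,q)$, $\SU(p,q)$ or $\Sp(p,q)$, and $H$ is the identity component of the pointwise stabilizer of a nondegenerate subspace $D$ of dimension $r<\min(p,q)$. In the orthogonal case we also require $p+q\ge2r+3$.
\item $\dim H>\dim P$. For split or complex groups this includes $F_4\subset E_6$, $E_6\subset E_7$, $E_7\subset E_8$, $B_4\subset F_4$ and $G_2\subset B_3$.
\end{enumerate}
\end{prop}

\begin{proof}
Case (5) follows from $\dim G=\dim P+\dim N$. In the other cases a minimal parabolic subgroup is the stabilizer of a maximal flag, which is isotropic in (3) and (4). Its nilradical contains the nilradical of the stabilizer of each member $F$ of the flag. It therefore suffices to find, for a suitable $F$, a nonzero element of $\goh$ in the latter.

In (1) write the space as $V_1\oplus V_2$, where $H=\SL(V_1)$ and $\dim V_2=n-k$. Take $\dim F=n-k+1$. There is a nonzero vector $e\in F\cap V_1$. Since $\dim(F+V_2)\le2(n-k)+1<n$, there is also a nonzero linear form $\ell$ vanishing on $F+V_2$. The map $x\mapsto\ell(x)e$ is as required.

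In (2) and (3) use $x\mapsto\omega(e,x)e$, where $\omega$ is the symplectic form. In (2), $e$ spans the line $F$. In (3), $F$ is Lagrangian and $e$ is a nonzero vector of $F$ in the $2k$-dimensional subspace on which $H$ acts.

In (4) take $\dim F=r+1$ and a nonzero $e\in F\cap D^\perp$. In the two unitary cases use $x\mapsto e\,i\,\langle e,x\rangle$. In the orthogonal case we have $\dim(F^\perp\cap D^\perp)\ge p+q-2r-1\ge2$. Choose $e'$ in this space, independent of $e$, and use $x\mapsto\langle x,e\rangle e'-\langle x,e'\rangle e$. This map kills $D$ and $F$, sends $F^\perp$ into $F$, and has image in $F^\perp$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $p>q\ge2$ and $2\le k\le p$, and consider $\SO(k,1)\subset\SO(p,q)$. For $k=p$ this subgroup is large by (4). For $k<p$ the conclusion of Theorem~\ref{thm:main} fails, by a known construction.

Indeed, add a negative unit vector of $\bR^{k,1}$ to a positive unit vector orthogonal to $\bR^{k,1}$. The sum spans an isotropic line that is orthogonal to no isotropic line of $\bR^{k,1}$, and such lines form an open set. Take a cocompact lattice of $\SO(k,1)$, and a Zariski dense Schottky group whose limit set lies in this open set. By the combination theorem of \cite{DKL}, suitable subgroups of finite index in these two groups generate a discrete free product. A free product does not have property (T), so it is not a lattice in $\SO(p,q)$.
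\end{rem}

From now on $H$ and $\Gamma$ are as in Theorem~\ref{thm:main}. Put
\[
\gov(g)=\Ad(g)\goh\cap\gon,
\]
and let $\cU\subset G$ be the Zariski open set on which $\dim\gov(g)$ takes its minimal value $d_0\geq1$. The map $\gov$ is continuous on $\cU$. It satisfies $\gov(ngh)=\Ad(n)\gov(g)$ for $n\in N$ and $h\in H$. Define
\[
\gow=\sum_{g\in\cU}\gov(g).
\]
This space is nonzero and $\Ad(N)$-invariant, so it is an ideal of $\gon$. We put $W=\exp\gow$ and $d=\dim\gow$, and we let $\sigma\geq1$ be the nilpotency class of $\gow$.

\begin{lem}\label{lem:span}
There are $\gamma_1,\dots,\gamma_d\in\Gamma\cap\cU$ and a basis $v_1,\dots,v_d$ of $\gow$ with $v_j\in\gov(\gamma_j)$.
\end{lem}

\begin{proof}
Let $\ell$ be a linear form on $\gon$ that vanishes on $\gov(\gamma)$ for all $\gamma\in\Gamma\cap\cU$. The set
\[
Z_\ell=\{g\in G:\dim(\Ad(g)\goh\cap\ker\ell)\ge d_0\}
\]
is Zariski closed, and $Z_\ell\cup(G\setminus\cU)$ contains $\Gamma$. As $\Gamma$ is Zariski dense, $\cU\subset Z_\ell$. This means that $\ell$ vanishes on $\gow$. Hence the spaces $\gov(\gamma)$ with $\gamma\in\Gamma\cap\cU$ span $\gow$.
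\end{proof}

These are the elements $\gamma_j$ of Theorem~\ref{thm:main}. They need not be distinct.

\section{Applying recurrence of unipotent flows}\label{sec:rec}

We first describe a way to move along an orbit from one visit of a set to another, so that the elapsed time is nearly uniform at most scales.

Let $T$ be an invertible measure preserving transformation of a finite measure space $(Y,m)$, and let $O\subset Y$ have positive measure. For an integer $l\ge0$ and $z\in Y$ put
\[
n_l(z)=\#\{0\le i<2^l:T^iz\in O\}.
\]
An \emph{$l$-step} from a point $y\in O$ is the following random move. Choose $\theta$ uniformly in $\{0,\dots,2^l-1\}$ and put $z=T^{-\theta}y$. Then choose $\theta'$ uniformly among the $n_l(z)$ times $0\le i<2^l$ with $T^iz\in O$. The step ends at
\[
y'=T^{\theta'}z=T^{\theta'-\theta}y\in O.
\]
Let $y$ be uniformly distributed in $O$, and define
\[
\varphi(l)=\bE\log\frac{2^l}{n_l(z)}.
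\]

\begin{lem}\label{lem:step}
\begin{enumerate}
\item The pair $(y',\theta')$ has the same law as $(y,\theta)$.
\item For $0\le l'\le l$ we have
\[
\sH\bigl(\lfloor\theta'/2^{l'}\rfloor\bigm| y,\theta\bigr)=(l-l')\log2-\bigl(\varphi(l)-\varphi(l')\bigr).
\]
\item The function $\varphi$ is nondecreasing, and $0\le\varphi\le\log\bigl(m(Y)/m(O)\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
With respect to the product of $m$ and counting measure, the pair $(z,\theta)$ has density $1_O(T^\theta z)/(2^lm(O))$. So, given $z$, the variable $\theta$ is uniform among the visiting times, and $\theta'$ is an independent copy of it. This proves (1).

For (2) write $\theta'=2^{l'}b+\theta''$ with $0\le\theta''<2^{l'}$, and put $z''=T^{-\theta''}y'=T^{2^{l'}b}z$. By (1), $\theta''$ is uniform and independent of $y'$. Hence $z''$ has the law of the point $z$ in an $l'$-step. Given $(y,\theta)$, the value of $b$ that occurs has probability $n_{l'}(z'')/n_l(z)$. Thus
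\[
\sH(b\mid y,\theta)=\bE\log n_l(z)-\bE\log n_{l'}(z''),
\]
which is (2).

Since $b$ takes at most $2^{l-l'}$ values, (2) shows that $\varphi$ is nondecreasing. Clearly $\varphi\ge0$. Finally, $z$ has density $n_l(z)/(2^lm(O))$, so $\bE[2^l/n_l(z)]\le m(Y)/m(O)$. Jensen's inequality gives the upper bound in (3).
\end{proof}

We apply this to unipotent flows on closed orbits of the conjugates of $H$. Fix a subgroup $\Delta$ of finite index $V$ in $\Gamma\cap H$, and put
\[
H_j=\gamma_jH\gamma_j^{-1},\quad\Delta_j=\gamma_j\Delta\gamma_j^{-1},\quad\Lambda=\langle\Delta_1,\dots,\Delta_d\rangle\subset\Gamma,\quad X=G/\Lambda.
\]
If $g\gamma_j\in\cU$, let $v_j(g)$ be the orthogonal projection of $v_j$ to $\gov(g\gamma_j)$. Then $v_j(g)$ is continuous in $g$ and depends only on the coset $gH_j$. Also $v_j(e)=v_j$ and
\begin{equation}\label{eq:direction}
v_j(g)\in\gow\cap\Ad(g)\operatorname{Lie}(H_j).
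\end{equation}

Fix a compact neighborhood $O_0$ of the identity in $G$. Let $k\ge1$ be an integer, to be chosen in \S\ref{sec:growth}. Choose an open neighborhood $O=O_k\subset O_0$ of the identity, independent of $\Delta$, such that $O^{-1}O\cap\Gamma=\{e\}$ and
\begin{equation}\label{eq:frozen}
g\gamma_j\in\cU\quad\text{and}\quad\|v_j(g)-v_j\|\le2^{-\sigma k}\qquad\text{for all $g\in O$ and all $j$.}
\end{equation}
The set $O$ embeds in $X$ and in each $G/\Delta_j$.

Let $Y_j=OH_j/\Delta_j\subset G/\Delta_j$, and define $T_j:Y_j\to Y_j$ by
\[
T_j(g\Delta_j)=\exp(v_j(g))\,g\Delta_j .
\]
The group $H_j$ has a lattice, so it is unimodular. Hence $m$ disintegrates over $G/H_j$ into invariant measures on the fibers $gH_j/\Delta_j$, and each fiber has mass $\ll V$. In particular $m(Y_j)\ll V$. By \eqref{eq:direction}, $T_j$ acts on the fiber $gH_j/\Delta_j$ as translation by a single element of $gH_jg^{-1}$. So $T_j$ is invertible and preserves $m$, and
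\[
T_j^n(g\Delta_j)=\exp(nv_j(g))\,g\Delta_j\qquad(n\in\bZ).
\]

Lemma~\ref{lem:step} therefore applies to $T_j$ and $O\subset Y_j$. We write $\varphi_j$ for the resulting function. Then
\begin{equation}\label{eq:phi}
0\le\varphi_j(l)\le\log V+O_k(1)\qquad\text{for all }l.
\end{equation}
Since $\Delta_j\subset\Lambda$, an $l$-step for $T_j$ from $g\in O$ to $g'\in O$ satisfies
\begin{equation}\label{eq:move}
g'\Lambda=\exp\bigl((\theta'-\theta)v_j(g)\bigr)\,g\Lambda .
\end{equation}
Thus the steps for the different $T_j$ all move a point of $X$ inside its $W$-orbit.

\section{From returns along lines to returns along $W$}

We identify $W$ with $\gow$ by the exponential map, so that Lebesgue measure is a left and right Haar measure. The following description of $W$ at large scales is standard; see \cite{Gui}.

Let $\gow=\gow^1\supset\dots\supset\gow^\sigma$ be the lower central series, and choose complements $\gow^i=\gom_i\oplus\gow^{i+1}$. For $r>0$ let $\delta_r$ be the linear map that acts on $\gom_i$ as multiplication by $r^i$. Put
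\[
W_r=\Bigl\{\textstyle\sum_ix_i:\ x_i\in\gom_i,\ \|x_i\|\le r^i\Bigr\},\qquad Q=\sum_ii\dim\gom_i .
\]
We normalize Lebesgue measure by $\vol(W_1)=1$. Then $\vol(W_r)=r^Q$ and $W_r^{-1}=W_r$.

By the Campbell--Hausdorff formula, the rescaled group law
\[
x*_ry=\delta_{1/r}(\delta_rx\cdot\delta_ry)
\]
is a polynomial in $x$, $y$ and $1/r$. Its value $x*y$ at $1/r=0$ is the group law of the graded Lie algebra of $\gow$, which is generated by $\gom_1$. The translations for $*$ preserve Lebesgue measure. The maps $\delta_r$ are automorphisms for $*$, so
\begin{equation}\label{eq:balls}
W_r*W_r\subset W_{c_1r}\qquad\text{for all }r>0.
\end{equation}
Let $\bar v_j$ be the component of $v_j$ in $\gom_1$. The vectors $\bar v_j$ span $\gom_1$.

\begin{lem}[Cf.~\cite{Kr}]\label{lem:chow}
There are indices $j_1,\dots,j_d$ such that the polynomial map
\[
\Phi:\bR^d\to\gow,\qquad\Phi(s)=(s_d\bar v_{j_d})*\dots*(s_1\bar v_{j_1}),
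\]
has Jacobian determinant not identically zero. Its degree is at most $\sigma$.
\end{lem}

\begin{proof}
Suppose $i<d$, and that the product of the first $i$ factors is an immersion at some point. Near this point its image is a submanifold $S$ of dimension $i$. The right invariant vector fields defined by the $\bar v_j$ cannot all be tangent to $S$ everywhere. Otherwise their brackets would be tangent too, and these span every tangent space. Choose $j_{i+1}$ so that the corresponding field is not tangent to $S$ at some point. The product of $i+1$ factors is then an immersion at a point with $s_{i+1}=0$. The degree bound holds because brackets of length greater than $\sigma$ vanish.
\end{proof}

We now define the quantity that measures returns. Let $\Omega\subset X$ be the image of the compact set $KW_1O_0$. It is $K$-invariant and $m(\Omega)\ll1$. For $g\in O$ and $R\ge1$ put
\[
E(g)=\{w\in W:wg\Lambda\in\Omega\},\qquad\Psi(R)=\frac1{m(O)}\int_O\log\vol\bigl(E(g)\cap W_R\bigr)\,dm(g).
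\]
Since $W_1\subset E(g)$, we have $0\le\Psi(R)\le Q\log R$. The function $\Psi$ is nondecreasing.

The next lemma is the main step. Its constants do not depend on $k$, and this is essential.

\begin{lem}\label{lem:scale}
There are an integer $a\ge1$ and constants $c_2,\kappa_3$, all independent of $k$ and $\Delta$, such that for every $l\ge\sigma k$
\[
\Psi(2^{l+a})\ge\Psi(2^{l-k})+Qk\log2-c_2-\kappa_3D(l),
\]
where
\[
D(l)=\sum_{i=1}^d\bigl(\varphi_{j_i}(l)-\varphi_{j_i}(l-\sigma k)\bigr)\ge0.
\]
\end{lem}

\begin{proof}
Put $L=2^l$ and $M=2^{\sigma k}$, so that $M\le L$.

\emph{Step 1: a random element of $W$.}
Choose $g_0$ uniformly in $O$. For $i=1,\dots,d$ perform an $l$-step for $T_{j_i}$ from $g_{i-1}$. Denote its end point by $g_i$ and its two times by $\theta_i$ and $\theta_i'$. The variables $g_0,\theta_1,\dots,\theta_d$ are taken to be independent, and we write $\cS=(g_0,\theta_1,\dots,\theta_d)$. By Lemma~\ref{lem:step}(1), each $g_i$ is uniform in $O$. By \eqref{eq:move},
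\begin{equation}\label{eq:xi}
g_d\Lambda=\xi g_0\Lambda,\qquad\text{where }\xi=\xi_d\cdots\xi_1,\quad\xi_i=(\theta_i'-\theta_i)\,v_{j_i}(g_{i-1})\in W.
\end{equation}

\emph{Step 2: the entropy of the times.}
Let $b_i=\lfloor M\theta_i'/L\rfloor$. Given $\cS$ and $\theta_1',\dots,\theta_{i-1}'$, the law of $\theta_i'$ depends only on $(g_{i-1},\theta_i)$. The chain rule and Lemma~\ref{lem:step}(2) give
\[
\sH(b_1,\dots,b_d\mid\cS)\ge\sum_{i=1}^d\sH(b_i\mid g_{i-1},\theta_i)=d\log M-D(l).
\]
Let $u_1,\dots,u_d$ be uniform in $[0,1)$ and independent of each other and of all previous choices. Define $s\in[-1,1]^d$ by
\[
s_i=\frac{b_i+u_i}M-\frac{\theta_i}L .
\]
Given $\cS$, the point $s$ has bounded density, and
\[
\sh(s\mid\cS)=\sH(b_1,\dots,b_d\mid\cS)-d\log M\ge-D(l).
\]
Apply Lemma~\ref{lem:poly} conditionally on $\cS$. With $\kappa_3=1+2(\dim G)^2$ we obtain
\begin{equation}\label{eq:lower}
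\sh(\Phi(s)\mid\cS)\ge-\kappa_3D(l)-O(1).
\end{equation}

\emph{Step 3: rescaling.}
We have $|(\theta_i'-\theta_i)/L-s_i|\le1/M$. Together with \eqref{eq:frozen} and $1/L\le1/M$, this gives
\[
\delta_{1/L}\xi_i=s_i\bar v_{j_i}+O(1/M).
\]
Let $\omega$ denote the collection of all the random variables chosen so far. Given $\omega$, choose $\zeta$ uniformly in $E(g_d)\cap W_{2^{l-k}}$, and put
\[
Z=\zeta\xi,\qquad\bar Z=\delta_{1/L}Z,\qquad\bar\zeta=\delta_{1/L}\zeta\in W_{2^{-k}}.
\]
Then $\bar Z$ is the $*_L$-product of $\bar\zeta,\delta_{1/L}\xi_d,\dots,\delta_{1/L}\xi_1$. These factors are bounded, and on bounded sets $*_L$ differs from $*$ by $O(1/L)$. Hence
\begin{equation}\label{eq:approx}
\bar Z=\bar\zeta*\Phi(s)+O(1/M).
\end{equation}

In particular $\bar Z$ is bounded, so $Z\in W_{2^{l+a}}$ for an integer $a\ll1$. By \eqref{eq:xi} we have $Zg_0\Lambda=\zeta g_d\Lambda\in\Omega$. Therefore
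\begin{equation}\label{eq:range}
Z\in E(g_0)\cap W_{2^{l+a}}.
\end{equation}

Next, \eqref{eq:approx} can be written as $\bar Z=\eta*\bar\zeta*\Phi(s)$ with $\|\eta\|\ll2^{-\sigma k}$. Such an $\eta$ lies in $W_r$ for some $r\ll2^{-k}$. By \eqref{eq:balls} it follows that
\[
\Phi(s)\in W_{c_32^{-k}}*\bar Z.
\]
The set on the right is determined by $Z$ and has volume $(c_32^{-k})^Q$. So (E-1) gives
\begin{equation}\label{eq:upper}
\sh(\Phi(s)\mid\cS,Z)\le-Qk\log2+O(1).
\end{equation}

\emph{Step 4: comparing the two scales.}
By \eqref{eq:range} and (E-1), we have $\sh(Z\mid\cS)\le\Psi(2^{l+a})$. Given $\omega$, the point $Z$ is uniform in a right translate of $E(g_d)\cap W_{2^{l-k}}$. Since $g_d$ is uniform in $O$, this gives $\sh(Z\mid\omega)=\Psi(2^{l-k})$. Both $\cS$ and $\Phi(s)$ are functions of $\omega$. Hence by (E-2)
\begin{align*}
\Psi(2^{l+a})-\Psi(2^{l-k})&\ge\sI(Z;\omega\mid\cS)\ge\sI(Z;\Phi(s)\mid\cS)\\
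&=\sh(\Phi(s)\mid\cS)-\sh(\Phi(s)\mid\cS,Z).
\end{align*}
The lemma now follows from \eqref{eq:lower} and \eqref{eq:upper}.
\end{proof}

\section{Effective growth of the return set}\label{sec:growth}

We sum Lemma~\ref{lem:scale} over scales. The loss $c_2$ occurs at every scale, and we make it negligible by taking $k$ large. The losses $D(l)$ telescope, so their sum is bounded in terms of $V$.

\begin{prop}\label{prop:growth}
There is $\kappa_4$ with the following property. For every $0<\varepsilon<1$ there is $k$, independent of $\Delta$, such that
\[
\Psi(R)\ge(Q-\varepsilon)\log R-\kappa_4\log V-O_\varepsilon(1)\qquad\text{for all }R\ge1.
\]
\end{prop}

\begin{proof}
Since $a$ and $c_2$ do not depend on $k$, we can choose $k$ so that
\[
Qk\log2-c_2\ge(Q-\varepsilon)(k+a)\log2 .
\]
For $t\ge0$ put $l_t=\sigma k+t(k+a)$ and $R_t=2^{l_t-k}$. Then $R_{t+1}=2^{l_t+a}$, and Lemma~\ref{lem:scale} gives
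\[
\Psi(R_{t+1})\ge\Psi(R_t)+(Q-\varepsilon)\log\frac{R_{t+1}}{R_t}-\kappa_3D(l_t).
\]
Every integer lies in at most $\sigma$ of the intervals $(l_t-\sigma k,l_t]$. The functions $\varphi_j$ are nondecreasing and satisfy \eqref{eq:phi}. Therefore
\[
\sum_{t\ge0}D(l_t)\le d\sigma\log V+O_k(1).
\]
Summing over $t$ and using $\Psi(R_0)\ge0$ proves the proposition for $R=R_t$, with $\kappa_4=\kappa_3(\dim G)^2$. The general case follows because $\Psi$ is nonnegative and nondecreasing, and $R_{t+1}/R_t=2^{k+a}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

It remains to compare Proposition~\ref{prop:growth} with the decay of matrix coefficients along $W$.

\begin{lem}\label{lem:average}
There is $\kappa_5\le1/2$ such that for all $R\ge1$
\[
\int_{W_R}m(\Omega\cap w^{-1}\Omega)\,dw\ll R^Q\Bigl(\frac1{m(X)}+R^{-\kappa_5}\Bigr).
\]
\end{lem}

\begin{proof}
For $x\in\gow$, the operator $\ad x=\log\Ad(\exp x)$ is a fixed polynomial of degree less than $\dim G$ in $\Ad(\exp x)$. Hence $\|x\|\ll\|\Ad(\exp x)\|^{\dim G}$. The set of $x\in\gow$ with $\|x\|\le R^{1/2}$ has volume $\ll R^{d/2}\le R^{Q-1/2}$, and there we bound the integrand by $m(\Omega)\ll1$. On the rest of $W_R$, \eqref{eq:decay} bounds the integrand by a constant times $m(X)^{-1}+R^{-\kappa_2/(2\dim G)}$.
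\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:growth} with $\varepsilon=\kappa_5/2$. This fixes $k$ and $O$, independently of $\Delta$. The set $O$ embeds in $X$, and its image lies in $\Omega$. By Jensen's inequality and Fubini's theorem,
\[
e^{\Psi(R)}\le\frac1{m(O)}\int_O\vol\bigl(E(g)\cap W_R\bigr)\,dm(g)\le\frac1{m(O)}\int_{W_R}m(\Omega\cap w^{-1}\Omega)\,dw.
\]
Proposition~\ref{prop:growth} and Lemma~\ref{lem:average} now give a constant $c_4\ge1$ such that
\[
R^{-\varepsilon}V^{-\kappa_4}\le c_4\Bigl(\frac1{m(X)}+R^{-2\varepsilon}\Bigr)\qquad\text{for all }R\ge1.
\]
Choose $R$ so that $R^\varepsilon=2c_4V^{\kappa_4}$. Then $c_4R^{-2\varepsilon}$ is half of the left hand side, and we obtain
\[
m(G/\Lambda)=m(X)\le4c_4^2V^{2\kappa_4}.
\]
Thus $\Lambda$ is a lattice, and so is the discrete group $\Gamma\supset\Lambda$. Finally,
\[
[\Gamma:\Lambda]=\frac{m(G/\Lambda)}{m(G/\Gamma)}\ll V^{2\kappa_4},
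\]
which is the second assertion with $\kappa_1=2\kappa_4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
Let $\Gamma\supset\Delta$ be discrete. Then $\Gamma\cap H$ is a lattice in $H$ that contains $\Delta$ with finite index. By Borel's density theorem, the Lie algebra of the Zariski closure of $\Gamma$ contains $\goh$. By maximality it equals $\goh$ or $\gog$.

In the first case $H$ is the identity component of the group of real points of this Zariski closure. So $\Gamma\cap H$ has finite index in $\Gamma$, and hence so does $\Delta$.

In the second case $\Gamma$ is a lattice by Theorem~\ref{thm:main}, and it is arithmetic by \cite{Ma}. Pass to the adjoint group of $G$. There are then a $\bQ$-group $\bG'$ and a surjection $\rho:\bG'(\bR)^\circ\to G$ with compact kernel, such that the image of the integer points is commensurable with $\Gamma$. Let $\mathbb H'$ be the Zariski closure of $\rho^{-1}(\Delta)\cap\bG'(\bZ)$. This is a $\bQ$-group, and by Borel's density theorem $\rho$ maps $\mathbb H'(\bR)^\circ$ onto $H$ with compact kernel. The integer points of $\mathbb H'(\bR)^\circ$ map to a discrete subgroup of $H$ that contains a subgroup of finite index in $\Delta$. This image is therefore commensurable with $\Delta$, and $\Delta$ is arithmetic.
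\end{proof}

\end{document}
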